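# Optimal randomness extractors need not be quantum-proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open whether every randomness extractor stays secure against quantum side information after a moderate loss in parameters. We show that the answer is no. For every $\delta>0$, all large $m$ and all $n\ge 2m$, there is an extractor from $n$ bits to $m$ bits, with optimal seed length and entropy loss, whose error is $2^{-\Omega(m)}$ on all sources of min-entropy $(1+\delta)m$. Yet an adversary storing $\delta n$ qubits about a uniform source distinguishes its output from uniform with advantage $1-2^{-\Omega(m)}$. The same holds for two-source extractors. One step of the proof resembles the Junge–Parcet method of transference by independent copies.

## 1. The problem and the results

Logarithms are to base 2, $U_m$ is uniform on $\{0,1\}^m$, and TV is total variation distance. Let $F:\{0,1\}^n\times\mathcal S\to\{0,1\}^m$, with seed $s$ uniform in a finite set $\mathcal S$. The *classical error* of $F$ is
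$$C(F,k)=\max_X\ \mathbb E_s\,\mathrm{TV}\big(F(X,s),U_m\big),$$
where $X$ has min-entropy at least $k$, that is, $\Pr[X=x]\le 2^{-k}$ for all $x$. If $C(F,k)\le\varepsilon$, then $F$ is a (strong) *$(k,\varepsilon)$-extractor*.

The *quantum error* is
$$Q(F,k)=\sup\ \frac12\,\mathbb E_s\sum_y\Big\|\sum_{x:F(x,s)=y}\rho_x-2^{-m}\sum_x\rho_x\Big\|_1 .$$
The supremum is over positive semidefinite matrices with $\sum_x\operatorname{tr}\rho_x=1$ and conditional min-entropy at least $k$. This means that some $\sigma$ with $\operatorname{tr}\sigma\le2^{-k}$ satisfies $\rho_x\le\sigma$ for all $x$. Both errors are nonincreasing in $k$.

Against classical side information (diagonal $\rho_x$), every $(k,\varepsilon)$-extractor has error at most $2\varepsilon$ at entropy $k+\log(1/\varepsilon)$. The quantum analogue was left open by Berta, Fawzi and Scholz [BFS].

**Problem.** Is every extractor quantum-proof after a moderate loss? For example, does $C(F,k)\le\varepsilon$ imply $Q\big(F,O(k+\log\frac1\varepsilon)\big)\le \mathrm{poly}(m)\sqrt\varepsilon$?

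### Best previous results

- Particular constructions are quantum-proof, including two-universal hashing [R] and Trevisan's extractor [DPVR].
- König and Terhal [KT] gave a positive answer for $m=1$.
- Every $(k,\varepsilon)$-extractor satisfies $Q(F,k+1)=O(2^{n-k}\varepsilon)$ and
$$Q\big(F,k+\log(2/\varepsilon)\big)=O\big(\sqrt{2^m\varepsilon}\,\big),\tag{1}$$
by [BFS]. Arnon-Friedman, Portmann and Scholz [APS] proved the analogue of (1) for two-source extractors.
- The best separation I know is due to Gavinsky, Kempe, Kerenidis, Raz and de Wolf [GKKRW]. Their extractor has error $\varepsilon$ at entropy $n-\Theta(\varepsilon n/\sqrt m)$ and is broken by $O((n/m)\log n)$ qubits. This requires almost full entropy, and the gap between the errors is only polynomial in $m$. It therefore leaves the Problem open.

This account is from memory, as I could not search the literature. None of these results is used in the constructions below.

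### New results

A **$(b,\alpha)$-attack** on $F$ consists of unit vectors $\psi_x$ in a Hilbert space of dimension at most $2^b$ and operators $0\le P_{s,y}\le I$ such that, for *all* $x$ and $s$,
$$\langle\psi_x,P_{s,F(x,s)}\psi_x\rangle\ge1-\alpha,\qquad 2^{-m}\sum_yP_{s,y}\le\alpha I. \tag{2}$$
The attack is *seedless* if $P_{s,y}$ does not depend on $s$.

Such an attack gives
$$Q(F,n-b)\ge1-2\alpha.\tag{3}$$
Indeed, take $\rho_x=2^{-n}|\psi_x\rangle\langle\psi_x|$ and $\sigma=2^{-n}I$. For each seed, the test $\bigoplus_yP_{s,y}$ accepts the true output with probability at least $1-\alpha$. It accepts an independent uniform output with probability at most $\alpha$.

**Theorem 1.** Let $t\ge1$, $m\ge1200t$ and $n\ge k:=m+2t+4$ be integers. Put
$$d=\lceil\log(n-k+1)\rceil+2t+4,\qquad b=400\,n\sqrt{t/m}\,\log(m/t).$$
There is a $(k,2^{-t})$-extractor $\mathrm{Ext}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ that admits a $(b,2^{-t-2})$-attack. If $n\le2^{m/8}$, the attack can be taken seedless.

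The seed length $d$ and the entropy loss $k-m$ match the lower bounds of Radhakrishnan and Ta-Shma [RT] up to additive constants. The storage $b$ is $o(n)$ whenever $t=o(m)$.

**Corollary 2.** For every $\delta\in(0,1)$ there is $c>0$ such that, for all large $m$ and all $n\ge2m$, some extractor from $n$ bits to $m$ bits satisfies
$$C\big(\mathrm{Ext},(1+\delta)m\big)\le2^{-cm},\qquad Q\big(\mathrm{Ext},(1-\delta)n\big)\ge1-2^{-cm}.$$

This settles the Problem. Since $n$ is arbitrary, no general bound
$$Q\big(F,\Phi(k,m,\varepsilon)\big)\le2^{o(m)}\varepsilon^\gamma$$
holds, for any function $\Phi$ and any $\gamma>0$. Together with (1), this shows that the worst-case loss factor is $2^{\Theta(m)}$. If $\Phi$ is polynomial in $k$ and $\log(1/\varepsilon)$, we can take $n$ polynomial in $m$, so an extra factor $\mathrm{poly}(n)$ does not help either.

**Theorem 3.** With the parameters of Theorem 1 and $n\le2^{m/8}$, there is $E:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ such that:

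1. for all independent $X,X'$ of min-entropy at least $k$, the pair $(X',E(X,X'))$ is $2^{-t}$-close to $(X',U_m)$;
2. $E$ admits a seedless $(b,2^{-t-2})$-attack, with the second argument regarded as the seed.

So an exponential loss is also necessary in [APS], even for an adversary who knows nothing about the second source.

### The method

For a test $T\subseteq\mathcal S\times\{0,1\}^m$ of density $\mu(T)$, put $h_T(x)=\Pr_s[(s,F(x,s))\in T]-\mu(T)$. Then
$$C(F,k)=\max_T\max_X\ \mathbb E\,h_T(X).\tag{4}$$
For $\lambda=2^{n-k}\ge2$, this is comparable to the largest norm of an $h_T$ in the space $\mathcal K^\lambda_{1,\infty}=\lambda L_1+L_\infty$.

Junge and Parcet transfer estimates between spaces by embeddings made of independent copies, chosen to preserve the structure under study. Their central equivalence [JP, Theorem 3.7] is
$$\|h\|_{\mathcal K^\lambda_{1,\infty}}\sim\Big\|\sum_{x=1}^\lambda\pi_x(h)\otimes\delta_x\Big\|_{L_1(\ell_\infty^\lambda)},$$
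where the $\pi_x(h)$ are independent copies of $h$. It holds with both scalar and matrix coefficients.

For scalars, the right side is $\mathbb E\max_{x\le\lambda}|h(a_x)|$ with independent points $a_x$. So, for each test, independent copies turn a bound for sources of nearly full entropy into a bound for *all* sources on a smaller domain. A quantum attack as in (2) survives this operation.

Section 3 uses a similar random sampling. We prove the estimates directly, obtaining one realization that works for all tests and loses nothing in the attack. Section 2 constructs the exponential gap to be transferred.

Several ideas are borrowed, as follows. Pair parities and their analysis by hypercontractivity come from [GKKRW]. Our states are a qubit version of the weak coherent states of Arrazola and Lütkenhaus [AL]. The hashing step is the leftover hash lemma of Impagliazzo, Levin and Luby. Formula (4) is Zuckerman's view of extractors as samplers [Z].

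### Standard tools

- **Bonami's inequality** [O, Chapter 9]. For $f:\{0,1\}^w\to\mathbb R$ and $0\le\rho\le1$, we have $\sum_S\rho^{|S|}\hat f(S)^2\le\|f\|_{1+\rho}^2$, under the uniform measure.
- **Hoeffding's inequality.** An average of $L$ independent $[0,1]$-valued variables exceeds its mean by more than $\eta$ with probability at most $e^{-2\eta^2L}$.
- **Chernoff bounds.** A binomial $Z$ of mean $\nu$ satisfies $\Pr[Z<\nu/2]\le e^{-\nu/8}$ and $\Pr[Z>2\nu]\le e^{-\nu/3}$.
- **Rademacher averages** [SB, Chapter 26]. For bounded $V\subset\mathbb R^L$, let $\mathcal R(V)=\mathbb E\sup_{v\in V}\frac1L\sum_i\zeta_iv_i$, with independent uniform signs $\zeta_i$.
  - (R1) For i.i.d. $s_i$ and a bounded class of functions $\varphi$ on a finite set, $\mathbb E\sup_\varphi\big(\frac1L\sum_i\varphi(s_i)-\mathbb E\varphi\big)\le2\,\mathbb E\,\mathcal R(\{(\varphi(s_i))_i\}_\varphi)$.
  - (R2) Applying a 1-Lipschitz function to each coordinate does not increase $\mathcal R$.
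  - (R3) If $V$ lies in the convex hull of $2^w$ points of $[0,1]^L$, then $\mathcal R(V)\le\sqrt{2w/L}$.

## 2. An explicit exponential gap at high entropy

Losing a fraction $\theta$ of a string's entropy classically costs only a fraction $O(\theta^2)$ of the entropy of random pair parities. A quantum memory causes the same loss at storage rate $O(\theta^2\log(1/\theta))$. We hash the parities to a length that lies between their classical and quantum entropies.

Fix integers $\tau\ge1$, $r\ge96\tau$ and $w\ge8r$. Put
$$\theta=\sqrt{\tau/r},\qquad \ell=r-8\tau .$$

Consider a list of pairs $(i_j,i'_j)\in[w]^2$, $1\le j\le r$. Call pair $j$ *fresh* if $i_j\ne i_j'$ and neither index occurs in an earlier pair. Call the list *good* if at least $r/2$ pairs are fresh.

In a uniform list, pair $j$ fails to be fresh with probability at most $(4j-3)/w$. The expected number of failures is at most $2r^2/w\le r/4$. By Markov's inequality, at least half of all lists are good.

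A seed $s$ consists of a good list and a matrix $H\in\mathbb F_2^{\ell\times r}$. For $a\in\mathbb F_2^w$, define
$$z(a)=(a_{i_j}+a_{i_j'})_{j\le r},\qquad F(a,s)=Hz(a).$$

**Proposition 4.** This function satisfies $C(F,(1-\theta)w)\le2^{-\tau}$. It admits a $(b_0,2^{-\tau})$-attack with $b_0=48\,w\,\theta^2\log(1/\theta^2)$.

**Proof of the classical bound.** Let $A,A'$ be independent copies of a source of min-entropy at least $(1-\theta)w$. Its density $f$ with respect to the uniform measure satisfies $\mathbb Ef=1$ and $0\le f\le2^{\theta w}$. Hence, for $0\le\rho\le1$,
$$\|f\|_{1+\rho}^2\le(2^{\theta w\rho})^{2/(1+\rho)}\le2^{2\theta w\rho}.$$

Put $V=\sum_i(-1)^{A_i+A_i'}$. For $v=\pm1$ and real $\beta$, we have $e^{\beta v}=\cosh\beta\,(1+v\tanh\beta)$. Expand the product and apply Bonami's inequality with $\rho=|\tanh\beta|\le|\beta|$:
$$\mathbb Ee^{\beta V}=(\cosh\beta)^w\sum_S(\tanh\beta)^{|S|}\hat f(S)^2\le\exp\Big(\frac{w\beta^2}2+2(\ln2)\,\theta w|\beta|\Big).\tag{5}$$

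Let $\xi$ be an independent standard Gaussian, and take $\beta=\sqrt{2r}\,\xi/w$. The exponent in (5) becomes
$$\frac rw\xi^2+2(\ln2)\,\theta\sqrt{2r}\,|\xi|\le\frac{\xi^2}8+\frac{\xi^2}4+8(\ln2)^2\theta^2r .$$
Since $\mathbb Ee^{3\xi^2/8}=2$, $\theta^2r=\tau$ and $8\ln2<6$, averaging over $\xi$ gives
$$\mathbb E\,e^{rV^2/w^2}\le2^{1+6\tau}.$$

Given $A$ and $A'$, a uniform pair of indices has the same parity in both strings with probability $(1+V^2/w^2)/2$. For a uniform list, therefore,
$$\Pr[z(A)=z(A')]=2^{-r}\,\mathbb E(1+V^2/w^2)^r\le2^{1+6\tau-r}.$$
Conditioning on a good list at most doubles this probability. Two distinct vectors collide under $H$ with probability $2^{-\ell}$. Thus
$$2^\ell\Pr[F(A,s)=F(A',s)]-1\le2^{\ell+2+6\tau-r}=2^{2-2\tau}.$$

By Cauchy–Schwarz, any distribution $q$ on $\{0,1\}^\ell$ satisfies $\mathrm{TV}(q,U_\ell)\le\frac12(2^\ell\sum_yq_y^2-1)^{1/2}$. Averaging over $s$ and using concavity of the square root bounds the error by $2^{-\tau}$.

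**Proof of the quantum bound.** Put $p=24\tau/r\le1/4$ and
$$\phi_a=\bigotimes_{i=1}^w\big(\sqrt{1-p}\,|0\rangle+(-1)^{a_i}\sqrt p\,|1\rangle\big).$$
Given the seed, measure each fresh pair of qubits in the basis
$$|00\rangle,\quad|11\rangle,\quad(|01\rangle\pm|10\rangle)/\sqrt2 .$$
The weight-one component of pair $j$ is proportional to $|01\rangle+(-1)^{z_j(a)}|10\rangle$ and has squared norm $2p(1-p)$. With that probability the measurement reveals $z_j(a)$, and it never reports a wrong value.

Let $J$ be the set of revealed coordinates. Fresh pairs are disjoint, so $|J|$ is binomial with mean at least $rp(1-p)\ge18\tau$. Hence $\Pr[|J|<9\tau]\le e^{-2\tau}$.

Accept $y$ if $|J|\ge9\tau$ and $y=Hz'$ for some $z'$ that agrees with the revealed values. Let $\widetilde P_{s,y}$ be the corresponding projection. On the state $\phi_a$, the value $F(a,s)$ is accepted with probability at least $1-e^{-2\tau}$. Each measurement outcome accepts at most $2^{r-9\tau}=2^{\ell-\tau}$ values of $y$, so
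$$2^{-\ell}\sum_y\widetilde P_{s,y}\le2^{-\tau}I.\tag{6}$$

It remains to compress the states. Let $\Pi$ project onto the span of the basis strings of weight at most $2pw$. Its rank is at most
$$\sum_{i\le2pw}\binom wi\le\Big(\frac e{2p}\Big)^{2pw}\le2^{b_0}.$$
Since $pw\ge192\tau$, we have $1-\|\Pi\phi_a\|^2\le e^{-pw/3}\le e^{-64\tau}$. So $\psi_a=\Pi\phi_a/\|\Pi\phi_a\|$ is within trace distance $e^{-32\tau}$ of $\phi_a$.

On the range of $\Pi$, put $P_{s,y}=\Pi\widetilde P_{s,y}\Pi$. Inequality (6) is preserved. On the state $\psi_a$, the true output is accepted with probability at least $1-e^{-2\tau}-e^{-32\tau}\ge1-2^{-\tau}$. ∎

## 3. Transference by independent copies

The next theorem turns any extractor for high entropy into an extractor with optimal parameters, and preserves every attack.

**Theorem 5.** Let $t,m,n$ be positive integers with $n\ge k:=m+2t+4$. Put
$$g=n-k+1,\quad d=\lceil\log g\rceil+2t+4,\quad\Delta=2g+t+3,\quad\eta=2^{-t-2}.$$
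Suppose $F:\{0,1\}^w\times\mathcal S\to\{0,1\}^\ell$ admits a $(b,\alpha)$-attack, and that
$$w\ge\Delta,\qquad C(F,w-\Delta)\le\eta,\qquad m\ge3\ell+t+6+\log(w/g).\tag{7}$$
Then some $(k,2^{-t})$-extractor $\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ admits a $(b,\alpha)$-attack.

Suppose in addition that
$$m\ge3\ell+2t+8+\log w,\qquad 2^m\ge2n.\tag{8}$$
Then the attack can be taken seedless. There is also a function $E$ that has property 1 of Theorem 3 and admits a seedless $(b,\alpha)$-attack.

**Proof.** Write $N=2^n$, $M=2^m$, $K=2^k$ and $D=2^d$. Then $\eta^2K=M$ and $\eta^2D\ge g$. Let $L$ be the power of two with
$$8\cdot4^\ell w/\eta^2\le L<16\cdot4^\ell w/\eta^2 .$$
The last condition in (7) gives
$$L2^\ell\le gM/\eta\le DM.\tag{9}$$

*Step 1: independent copies of the seed.* Draw $s_1,\dots,s_L$ independently and uniformly from $\mathcal S$. For a source $A$ of min-entropy at least $w-\Delta$, put
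$$\varphi_A(s)=\mathrm{TV}(F(A,s),U_\ell)=\sum_y\big(\Pr[F(A,s)=y]-2^{-\ell}\big)_+ .$$
For fixed seeds and fixed $y$, the vectors $(\Pr[F(A,s_i)=y])_{i\le L}$ lie in the convex hull of the $2^w$ vectors $(\mathbf 1[F(a,s_i)=y])_{i\le L}$.

Apply (R1), bound the supremum of the sum over $y$ by the sum of the suprema, and apply (R2) and (R3) to each term. This gives
$$\mathbb E\sup_A\Big(\frac1L\sum_i\varphi_A(s_i)-\mathbb E_s\varphi_A(s)\Big)\le2\cdot2^\ell\sqrt{2w/L}\le\eta .$$
We can therefore fix the seeds so that $F_1(a,i)=F(a,s_i)$ satisfies $C(F_1,w-\Delta)\le2\eta$.

*Step 2: independent copies of the source.* For each $T\subseteq[L]\times\{0,1\}^\ell$, form $h_T$ as in (4) for $F_1$, and let $B_T=\{a:h_T(a)>2\eta\}$. This set has density less than $2^{-\Delta}$. Otherwise the uniform distribution on it would contradict Step 1.

Draw independent uniform points $a_x\in\{0,1\}^w$ for $x\in\{0,1\}^n$. Let $R=\eta K=M/\eta$, which is an integer. Note that $\log(eN/R)<g+t+3=\Delta-g$. The probability that, for some $T$, at least $R$ indices $x$ have $a_x\in B_T$ is at most
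$$2^{L2^\ell}\binom NR2^{-\Delta R}\le2^{L2^\ell}\Big(\frac{eN}R\,2^{-\Delta}\Big)^R<2^{L2^\ell-gR}\le1,$$
by (9). Fix points for which this event fails, and put $F_2(x,i)=F_1(a_x,i)$.

If $X$ has min-entropy at least $k$, then $\Pr[a_X\in B_T]\le R/K=\eta$ for every $T$. Since $h_T\le1$, we get $\mathbb Eh_T(a_X)\le3\eta$. By (4),
$$C(F_2,k)\le3\eta.\tag{10}$$

*Step 3: independent copies over each source point.* Let $\mathcal U=\{0,1\}^{m-\ell}$. By (9), $L\le D|\mathcal U|$. Both numbers are powers of two, so there is a map $\kappa:\{0,1\}^d\times\mathcal U\to[L]$ whose fibres have equal size. Draw independent uniform $u_{xj}\in\mathcal U$, and define
$$\mathrm{Ext}(x,j)=\big(u_{xj},\,F_2(x,\kappa(j,u_{xj}))\big).$$

Fix $B\subseteq\{0,1\}^n$ of size $K$ and $T\subseteq\{0,1\}^d\times\{0,1\}^m$. Consider
$$Z_{B,T}=\frac1{KD}\sum_{x\in B}\sum_j\mathbf 1_T\big(j,\mathrm{Ext}(x,j)\big).$$
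This is an average of $KD$ independent indicators. Its mean is the probability that $(j,u,F_2(X,\kappa(j,u)))\in T$, where $j$, $u$ and $X\in B$ are independent and uniform. Since $\kappa(j,u)$ is uniform, (10) bounds this mean by $\mu(T)+3\eta$. Hoeffding's inequality gives
$$\Pr[Z_{B,T}>\mu(T)+4\eta]\le e^{-2\eta^2KD}.$$

The number of pairs $(B,T)$ is at most
$$(eN/K)^K2^{DM}<e^{gK+DM}\le e^{2\eta^2KD}.$$
So some choice of the $u_{xj}$ works for all pairs. Every source of min-entropy at least $k$ is a mixture of uniform distributions on sets of size $K$. Hence $C(\mathrm{Ext},k)\le4\eta=2^{-t}$.

*Step 4: the attack survives.* From the attack $(\psi_a,P_{s,y})$ on $F$, define
$$\psi'_x=\psi_{a_x},\qquad P'_{j,(u,y)}=P_{s_{\kappa(j,u)},\,y}.$$
The first condition in (2) holds because it holds for $F$ at every input and seed. The second follows by averaging over $y$ and then over $u$.

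*Step 5: the additional claims.* Under (8) we have $L2^\ell\le M$, that is, $L\le|\mathcal U|$. So $\kappa$ can be chosen to depend on $u$ alone, and the attack is then seedless.

With this $\kappa$, draw independent uniform $u_{xx'}\in\mathcal U$ and put
$$E(x,x')=\big(u_{xx'},F_2(x,\kappa(u_{xx'}))\big).$$
The same seedless attack applies to $E$.

Fix sets $B,B'\subseteq\{0,1\}^n$ of size $K$ and a test $T\subseteq B'\times\{0,1\}^m$. As in Step 3, the average of $\mathbf 1_T(x',E(x,x'))$ over $B\times B'$ has mean at most $|T|/(KM)+3\eta$. It exceeds its mean by more than $\eta$ with probability at most $e^{-2\eta^2K^2}=e^{-2KM}$.

There are at most $2^{2nK+KM}\le2^{2KM}$ triples $(B,B',T)$. So some $E$ works for all of them. Convexity in each source gives property 1 of Theorem 3. ∎

## 4. Proofs of the main results

**Proof of Theorems 1 and 3.** Take $g$ and $\Delta$ as in Theorem 5. Apply Proposition 4 with
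$$\tau=t+2,\qquad r=\lfloor m/4\rfloor,\qquad\theta=\sqrt{\tau/r},\qquad w=\lceil\Delta/\theta\rceil+8r.$$
This is allowed because $3\le\tau\le3t$ and $r\ge300t\ge100\tau$. Since $\theta w\ge\Delta$, the resulting $F$ has $C(F,w-\Delta)\le2^{-t-2}$.

We check the remaining hypotheses of Theorem 5. We have $\Delta=2g+\tau+1\le2\tau g$, so
$$w\le2g\sqrt{\tau r}+1+8r\le9gr.$$
Since $r\ge300$, this gives $\log(w/g)\le r/3$. Also $3\ell+2t+8=3r-22\tau+4\le3r$. Therefore
$$3\ell+2t+8+\log(w/g)\le10r/3\le5m/6,$$
which implies (7). If $n\le2^{m/8}$, then $\log g\le m/8$ and $2^m\ge2n$, so (8) holds too.

It remains to bound the storage. We use
$$w\le\Delta/\theta+9r,\qquad\Delta\le2(n-k)+2\tau,\qquad\theta\le\min\{1/10,\ 4\sqrt{t/m}\}.$$
These give
$$b_0\le48(\Delta\theta+9\tau)\log\frac r\tau\le48\Big(8(n-k)\sqrt{t/m}+30t\Big)\log\frac mt .$$
Finally, $30t\le\sqrt{mt}\le k\sqrt{t/m}$. Hence $b_0\le384\,n\sqrt{t/m}\log(m/t)\le b$, and Theorem 5 gives both theorems. ∎

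**Proof of Corollary 2.** Choose $0<c\le\min\{1/2400,\delta/5\}$ so that $400\sqrt x\log(1/x)\le\delta$ for $0<x\le2c$. Put $t=\lceil cm\rceil$. For large $m$ we have $t\le2cm$. It follows that $m\ge1200t$, that $k\le(1+\delta)m\le n$, and that $b\le\delta n$. Apply Theorem 1 and (3). ∎

## 5. A lower bound on the storage

The following complement is in the spirit of Aaronson's simulation of quantum messages [A]. It uses the Golden–Thompson inequality $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$ for Hermitian matrices.

**Proposition 6.** Let $F:\{0,1\}^n\times\mathcal S\to\{0,1\}^m$ satisfy $C(F,k)\le1/4$, and let $t\ge1$. Every $(b,2^{-t-2})$-attack on $F$ has $b\ge(n-k)t/(m+1)$.

**Proof.** Put $\tau=t+2$ and $q=\lfloor(n-k)/(m+1)\rfloor+1$. Start from $B_0=\{0,1\}^n$ and $G_0=0$.

Suppose $|B_i|\ge2^k$, and let $\sigma_i=2^{\tau G_i}/\operatorname{tr}2^{\tau G_i}$. Choose a seed $s$ for which the output on the uniform source on $B_i$ is $1/4$-close to uniform. Fewer than half of the outputs have probability below $2^{-m-1}$. By (2) and Markov's inequality, fewer than half have $\operatorname{tr}(\sigma_iP_{s,y})>2^{1-\tau}$. Choose $y$ in neither class, and put
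$$B_{i+1}=\{x\in B_i:F(x,s)=y\},\qquad G_{i+1}=G_i+P_{s,y}.$$
Then $|B_{i+1}|\ge2^{-m-1}|B_i|$, so we can perform $q$ steps and $B_q$ is nonempty.

Since $2^{\tau P}\le I+2^\tau P$ for $0\le P\le I$, Golden–Thompson gives $\operatorname{tr}2^{\tau G_{i+1}}\le3\operatorname{tr}2^{\tau G_i}$. For $x\in B_q$, (2) gives $\langle\psi_x,G_q\psi_x\rangle\ge q(1-2^{-\tau})$. Hence
$$2^{\tau q(1-2^{-\tau})}\le\operatorname{tr}2^{\tau G_q}\le3^q2^b.$$
For $\tau\ge3$ we have $\tau2^{-\tau}+\log3<2$. Therefore $b\ge q(\tau-2)=qt$. ∎

Thus, for $k\le n/2$ and $t\ge2$, the attack in Theorem 1 can be achieved with $o(n)$ qubits **if and only if** $t=o(m)$.

**What is not claimed.** I have not determined the best constant $c$ in Corollary 2, or the exact storage rate between the orders $t/m$ and $\sqrt{t/m}\log(m/t)$. The extractor of Proposition 4 is explicit, but those of Theorems 1 and 3 are obtained probabilistically. The results do not decide whether a uniformly random function is quantum-proof.
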